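\documentclass[10pt]{article}
\usepackage{amsmath, amssymb, amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Div}{div}

\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\numberwithin{equation}{section}

\title{The half-space theorem for the Allen--Cahn equation\\ in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a nonconstant entire solution of the Allen--Cahn equation in $\R^N$ whose zero set lies in a half-space is one-dimensional. This was known for $N\le 3$, and the analogous statement for minimal hypersurfaces is false for $N\ge4$. No stability, monotonicity or energy bound is assumed. The result extends to ancient solutions of the parabolic equation and to general double-well potentials. We also show that a stationary solution whose zero set lies below the graph of $\kappa\log(1+|x'|)+C$ has density at most $1+\sqrt2\,\kappa$ at infinity, and is one-dimensional if $\kappa<1/\sqrt2$. This threshold is optimal for $N\ge4$.
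\end{abstract}

\section{Introduction}

Consider the Allen--Cahn equation
\begin{equation}\label{AC}
u_t=\Delta u+u-u^3,\qquad x=(x',x_N)\in\R^{N-1}\times\R,\quad N\ge2,
\end{equation}
and its stationary version
\begin{equation}\label{ACs}
\Delta u+u-u^3=0\qquad\text{in }\R^N.
\end{equation}
Throughout, solutions are classical and take values in $[-1,1]$. The simplest nonconstant ones are the planar layers $g(x\cdot\nu+b)$, where $g(z)=\tanh(z/\sqrt2)$, $|\nu|=1$ and $b\in\R$. Much work has gone into finding conditions under which a solution must be a layer. By the solution of the Gibbons conjecture \cite{BBG,BHM,F}, it suffices for \eqref{ACs} that $u\to\pm1$ uniformly as $x_N\to\pm\infty$; parabolic versions can be found in \cite{BH,MN}. Other conditions are minimality or monotonicity, see \cite{S,FV}, and stability or finite Morse index, see the recent papers \cite{CFFFS,LLWWWW,FS}. On their own, conditions of this second kind can only work in low dimensions, because of the examples in \cite{dPKW}.

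Most of these results are modelled on theorems about minimal hypersurfaces. The present paper is concerned with the half-space theorem of Hoffman and Meeks \cite{HM}, by which a connected, properly immersed minimal surface in a half-space of $\R^3$ is a plane. Hamel, Liu, Sicbaldi, Wang and Wei \cite{HLSWW} proved its counterpart for \eqref{ACs}: if $N\le3$, a nonconstant solution whose zero set lies in a half-space is a layer. For $N\ge4$ they obtained an alternative. Either the solution is a layer, or it lies strictly on one side of a layer and converges to it along a sequence of translations. They left open whether the second case occurs, and to our knowledge the question has remained open. The geometric analogy suggests that it does occur, since for $N\ge4$ the catenoid lies between two parallel hyperplanes. On the other hand, the solutions that Agudelo, del Pino and Wei \cite{AdPW} built from this catenoid have ends which diverge logarithmically.

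We show that the second case never occurs, not even among ancient solutions of \eqref{AC}.

\begin{theo}\label{main}
Let $N\ge2$, and let $u$ be a solution of \eqref{AC} in $\R^N\times(-\infty,0]$ such that
\begin{itemize}
\item[(U1)] there is $\theta>0$ with $u(x,t)\ge\theta$ whenever $x_N>0$ and $t\le0$.
\end{itemize}
Then either $u\equiv1$, or $u(x,t)=g(x_N+b)$ for some $b\in\R$.
\end{theo}

Nothing is assumed in the half-space $\{x_N<0\}$. A version for general potentials is given in Section~\ref{sec:frame}. For equilibria and for the Cauchy problem we obtain the following.

\begin{coro}\label{cor}
\begin{itemize}
\item[(i)] A nonconstant solution of \eqref{ACs} whose zero set lies in a half-space is a planar layer. Hence the convex hull of the zero set of a nonconstant solution is either a hyperplane or $\R^N$.
\item[(ii)] Let $u$ solve \eqref{AC} for $t>0$, with a continuous initial profile $u_0:\R^N\to[-1,1]$ such that $\inf_{\{x_N>0\}}u_0>0$. If $t_n\to\infty$ and $x_n\in\R^{N-1}\times\{0\}$, then every locally uniform limit of $u(\cdot+x_n,t_n)$ is either the constant $1$ or of the form $g(x_N+b)$.
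\end{itemize}
\end{coro}

Part (i) is new for $N\ge4$. Part (ii) should be compared with \cite{MN}, where the initial profile is controlled on both sides. In the stationary case we can also determine how far the zero set of a nonplanar solution has to leave a half-space. Let $\omega_{N-1}$ be the volume of the unit ball in $\R^{N-1}$, and let $c_W=\int_\R (g')^2$.

\begin{theo}\label{logthm}
Let $u$ be a nonconstant solution of \eqref{ACs}, and suppose that
\[
\{u=0\}\subset\{x_N\le\kappa\log(1+|x'|)+C_0\}
\]
for some $\kappa\ge0$ and $C_0\in\R$. Then the density at infinity
\[
\Theta(u):=\lim_{R\to\infty}\frac{1}{c_W\,\omega_{N-1}R^{N-1}}\int_{B_R}\Big(\frac12|\nabla u|^2+\frac14(1-u^2)^2\Big)dx
\]
is a positive integer, and $\Theta(u)\le1+\sqrt2\,\kappa$. If $\kappa<1/\sqrt2$, then $u$ is a planar layer.
\end{theo}

For $N\ge4$ the number $1/\sqrt2$ cannot be increased. Indeed, the two ends of the solutions in \cite{AdPW} are governed by radial solutions of a Liouville equation $\Delta q=a\,e^{-2\sqrt2q}$ in $\R^{N-1}$, and they satisfy $|x_N|=(1/\sqrt2+o(1))\log|x'|$.

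The proof of Theorem~\ref{main} follows the scheme by which Salda\~na and Weth \cite{SW}, building on work of Pol\'a\v cik \cite{P}, obtained asymptotic axial symmetry in radial domains. One starts from a reflection inequality at a single hyperplane and changes the hyperplane continuously. The inequality can only be lost at a position where a limit profile of the solution is symmetric. Here the limit profiles arise from translations in $x'$ and $t$, and the main point is that none of them, except the constant $1$, can be even about a horizontal hyperplane. The reason is that two parallel interfaces attract each other, whereas two parallel minimal hyperplanes do not. So the hyperplanes never stop, and $u$ is monotone in $x_N$. Before they can be rotated, the interface has to be confined to a slab. We achieve this by inserting convex functions of $x_N$ into Ilmanen's monotonicity formula \cite{I}, in the way Ecker and Huisken \cite{EH} inserted weights for the mean curvature flow.

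The reflection method goes back to \cite{A,GNN}, and its combination with limits of translates in half-spaces to Dancer \cite{D}. The comparison with layers in Lemma~\ref{slide} is a parabolic form of a sliding argument used in \cite{HLSWW}. The final rotation of the direction of monotonicity is the argument of \cite{BHM,BH}.

Section~\ref{sec:frame} contains the general statement and derives Theorem~\ref{main} and Corollary~\ref{cor} from it. In Section~\ref{sec:energy} we prove the weighted monotonicity formula, and in Section~\ref{sec:linear} we collect comparison results. Section~\ref{sec:proof} contains the proof of the general statement, and Section~\ref{sec:log} that of Theorem~\ref{logthm}.

We end with three remarks. First, the half-space in (U1) must be the same for all times: already on the line there are ancient solutions with two interfaces which separate slowly as $t\to-\infty$, see \cite{CGN}. Second, it matters that the two wells have equal depth. If the well at $-1$ is deeper, there are nonconstant radial equilibria tending to $1$ at infinity. Third, Theorem~\ref{logthm} gives another proof of Corollary~\ref{cor}(i). That proof relies on the deep results of \cite{HT,W}, which the proof of Theorem~\ref{main} does not need.

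\section{The framework}\label{sec:frame}

We consider the equation
\begin{equation}\label{eq}
u_t=\Delta u-W'(u)
\end{equation}
under the following assumptions on the potential.
\begin{itemize}
\item[(W1)] \emph{Wells of equal depth:} $W\in C^3([-1,1])$, $W>0$ in $(-1,1)$, and $W(\pm1)=W'(\pm1)=0$.
\item[(W2)] \emph{Nondegeneracy:} $W''(\pm1)>0$.
\end{itemize}
The potential need not be even, and it may have any number of critical points. From now on $g$ denotes the solution of $g'=\sqrt{2W(g)}$ with $g(0)=0$, and $c_W:=\int_{-1}^1\sqrt{2W}$. Equation \eqref{AC} corresponds to $W(u)=\frac14(1-u^2)^2$.

\begin{theo}\label{general}
Assume (W1) and (W2). Let $u:\R^N\times(-\infty,0]\to[-1,1]$ be a solution of \eqref{eq} such that
\begin{itemize}
\item[(U2)] $u(x,t)\to1$ as $x_N\to+\infty$, uniformly in $x'\in\R^{N-1}$ and $t\le0$.
\end{itemize}
Then either $u\equiv1$, or $u(x,t)=g(x_N+b)$ for some $b\in\R$.
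\end{theo}

By solving the Cauchy problem, we extend every ancient solution to an \emph{entire} solution $u:\R^N\times\R\to[-1,1]$. By parabolic estimates, entire solutions have uniformly bounded derivatives $u_t$, $\nabla u$, $D^2u$, $\nabla u_t$, and they form a compact set in $C^{2,1}_{loc}$. We let $\cH(u)$ be the set of all locally uniform limits of sequences $u(\cdot+x_n,\cdot+t_n)$ with $x_n\in\R^{N-1}\times\{0\}$ and $t_n\in\R$. This set takes the place of the omega limit set in \cite{SW}.

We fix $\delta\in(0,1)$ and $m>0$ such that
\begin{equation}\label{convex}
W''(s)\ge m^2\qquad\text{for }1-\delta\le|s|\le1,
\end{equation}
and we define the transition set of $u$ by
\[
Z:=\{(x,t)\in\R^N\times\R:\ |u(x,t)|\le1-\delta\}.
\]
We write $u_N=\partial u/\partial x_N$ and $a^\pm=\max\{\pm a,0\}$. The letters $c,C$ denote positive constants which may change from line to line.

Let us deduce Theorem~\ref{main} and Corollary~\ref{cor}. An ancient solution of \eqref{AC} with a positive lower bound is identically $1$, by comparison with solutions of $\xi'=\xi-\xi^3$ started at times tending to $-\infty$. Under (U1), this applies to every limit of translates of $u$ along points with $x_N\to+\infty$ and $t\le0$. Hence (U1) implies (U2), and Theorem~\ref{main} follows.

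For Corollary~\ref{cor}(i) we use a standard fact, cf.\ \cite{BCN}. Choose $\rho$ such that the first Dirichlet eigenvalue of $B_\rho$ is $\frac12$, and let $\phi$ be the eigenfunction with $\phi(0)=\max\phi=1$. For $0<s\le\frac12$, the functions $s\phi$ are strict subsolutions of \eqref{ACs} in $B_\rho$. Letting $s$ increase from $0$, we find that every solution of \eqref{ACs} satisfies
\begin{equation}\label{ball}
u>0\text{ in }\overline{B_\rho(x)}\quad\Longrightarrow\quad u(x)\ge\tfrac12.
\end{equation}
So if $u$ has no zeros in a half-space, then $u$ or $-u$ satisfies (U1) after a rigid motion. This proves the first statement in (i). The second follows because a convex set other than $\R^N$ lies in a half-space.

In (ii), $u$ lies above a solution depending only on $(x_N,t)$ whose initial profile is nondecreasing, equals $-1$ for $x_N\le0$, and is positive for large $x_N$. By \cite{FM}, this solution converges uniformly to a layer $g(x_N-b)$. Hence every limit of $u(\cdot+x_n,\cdot+t_n)$ is an entire solution lying above $g(x_N-b)$, and Theorem~\ref{general} applies to it.

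\section{Weighted energy estimates}\label{sec:energy}

In this section $u$ is an arbitrary entire solution of \eqref{eq}. We put
\[
E:=\tfrac12|\nabla u|^2+W(u),\qquad P:=E-|\nabla u|^2,\qquad A:=E-u_N^2=P+|\nabla_{x'}u|^2.
\]
The first lemma is Modica's inequality \cite{M} in its parabolic form \cite{BG}. We include the short proof, which follows \cite{CGS}.

\begin{lemma}\label{modica}
We have $|\nabla u|^2\le2W(u)$. In particular, $A\ge P\ge0$ and $E\le2W(u)$.
\end{lemma}

\begin{proof}
Suppose that $Q:=-P$ has a positive supremum. After passing to a limit of translates of $u$, we may assume that it is attained at $(0,0)$. On $\{Q>0\}$ we have $|\nabla u|^2\ge2Q>0$. Since $D^2u\,\nabla u=\nabla Q+W'(u)\nabla u$, on this set
\[
Q_t-\Delta Q=W'(u)^2-|D^2u|^2\le-2W'(u)\frac{\nabla u\cdot\nabla Q}{|\nabla u|^2}.
\]
By the strong maximum principle, $Q(\cdot,0)$ is constant. Then $|\nabla u(\cdot,0)|$ has a positive lower bound, which is impossible for a bounded function.
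\end{proof}

\begin{lemma}\label{decay}
If $\overline{B_r(x)}\times[t-r^2,t]$ does not meet $Z$, then $1-|u(x,t)|\le Ce^{-cr}$ and $E(x,t)\le Ce^{-cr}$, where $c$ and $C$ depend only on $N$ and $W$.
\end{lemma}

\begin{proof}
In this cylinder $u$ has a fixed sign, and $w=1-|u|$ satisfies $w_t\le\Delta w-m^2w$ by \eqref{convex}. The comparison principle gives
\[
w(y,s)\le e^{-m^2(s-t+r^2)}+\sum_{i=1}^N\frac{\cosh(m(y_i-x_i))}{\cosh(mr/\sqrt N)}
\]
in the cylinder. We evaluate this at $(x,t)$ and use $E\le2W(u)\le Cw^2$.
\end{proof}

For $(y,s)\in\R^N\times\R$ and $\tau>0$ we define a measure on $\R^N$ by
\[
d\mu^{y,s}_\tau:=E(x,s-\tau)\,G_\tau(x-y)\,dx,\qquad G_\tau(x):=(4\pi\tau)^{-\frac{N-1}2}e^{-\frac{|x|^2}{4\tau}},
\]
and we write $\mu_\tau:=\mu_\tau^{0,0}$. Note that
\begin{equation}\label{gauss}
G_\tau(x)=\rho_\tau(x')\,e^{-x_N^2/4\tau}\le\rho_\tau(x'),
\end{equation}
where $\rho_\tau$ is the heat kernel of $\R^{N-1}$, a probability density.

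\begin{prop}\label{mono}
Let $\chi\in C^2(\R)$ be nonnegative and convex, with $\chi,\chi',\chi''$ of at most exponential growth. Then
\begin{equation}\label{monoineq}
\frac{d}{d\tau}\int\chi(x_N)\,d\mu^{y,s}_\tau\ \ge\ \int\chi''(x_N)\,A(x,s-\tau)\,G_\tau(x-y)\,dx\ \ge\ 0.
\end{equation}
In particular, $\mu_\tau^{y,s}(\R^N)$ and $\int(x_N+L)^\pm\,d\mu^{y,s}_\tau$, $L\in\R$, are nondecreasing in $\tau$.
\end{prop}

\begin{proof}
We write $G=G_\tau(x-y)$ and $q=(x-y)\cdot\nabla u/(2\tau)$, so that $\nabla G\cdot\nabla u=-qG$. The solution is evaluated at time $s-\tau$. Integration by parts gives
\begin{equation}\label{m1}
\frac{d}{d\tau}\int\chi EG=\int\Big(\chi E\,\partial_\tau G+\chi G\,(u_t^2-u_tq)+\chi'G\,u_tu_N\Big).
\end{equation}
The symmetric tensor $T=E\,\mathrm{Id}-\nabla u\otimes\nabla u$ satisfies $\Div T=-u_t\nabla u$. Hence $\int T:DX=\int u_t\,\nabla u\cdot X$ for the field $X=\chi\nabla G-G\nabla\chi$. Since $T$ is symmetric, $T:DX=\chi\,T:D^2G-\chi''AG$. Moreover,
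\[
\Delta G=\partial_\tau G-\frac{G}{2\tau},\qquad D^2G(\nabla u,\nabla u)=\Big(q^2-\frac{|\nabla u|^2}{2\tau}\Big)G,
\]
so that $T:D^2G=E\,\partial_\tau G-(q^2+\frac P{2\tau})G$. Therefore
\[
\int\chi E\,\partial_\tau G=\int\Big(\chi G\Big(q^2+\frac P{2\tau}-u_tq\Big)+\chi''AG-\chi'G\,u_tu_N\Big).
\]
Inserting this into \eqref{m1}, we obtain
\[
\frac{d}{d\tau}\int\chi EG=\int\chi G\Big((u_t-q)^2+\frac P{2\tau}\Big)+\int\chi''AG,
\]
and \eqref{monoineq} follows from Lemma~\ref{modica}. For the last statement we take $\chi=1$ and mollifications of $(z+L)^\pm$.
\end{proof}

\section{Linear parabolic problems and comparison with layers}\label{sec:linear}

Differences of solutions of \eqref{eq}, as well as their derivatives in space and time, solve linear equations
\begin{equation}\label{lin}
w_t=\Delta w-V(x,t)\,w
\end{equation}
with bounded $V$. For $w=v_1-v_2$ we have $V=\int_0^1W''(sv_1+(1-s)v_2)\,ds$, and for a derivative of $u$ we have $V=W''(u)$. In the next lemma, $\Omega$ is $\R^N$ or an open half-space, and $J$ is $\R$ or $(-\infty,0]$.

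\begin{lemma}\label{mp}
\begin{itemize}
\item[(i)] Let $w\in C(\overline\Omega\times J)$ be a bounded solution of \eqref{lin} in $\Omega\times J$ with $w\ge0$ on $\partial\Omega\times J$. If $V\ge m^2$ wherever $w<0$, then $w\ge0$.
\item[(ii)] Let $v_1,v_2$ be entire solutions of \eqref{eq} with $v_1\ge v_2$ on $\partial\Omega\times J$. If $v_1<v_2$ somewhere in $\Omega\times J$, then there is a point of $\Omega\times J$ at which
\[
v_1<v_2,\qquad v_1<1-\delta,\qquad v_2>-1+\delta.
\]
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $s\in J$. The bounded function $w+\|w\|_\infty e^{-m^2(t-s)}$, $t\ge s$, is nonnegative on the parabolic boundary, and it is a supersolution of the heat equation wherever it is negative. So it is nonnegative, and we let $s\to-\infty$.

(ii) Suppose there is no such point. Then, wherever $v_1<v_2$, both values lie in $[1-\delta,1]$ or both lie in $[-1,-1+\delta]$. By \eqref{convex}, part (i) applies to $v_1-v_2$ and gives a contradiction.
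\end{proof}

The second part of the following lemma is the fact that has no counterpart for minimal hypersurfaces.

\begin{lemma}\label{slide}
Let $v$ be an entire solution of \eqref{eq} satisfying (U2).
\begin{itemize}
\item[(i)] There is $b\in\R$ such that $v\ge g(x_N-b)$ in $\R^N\times\R$.
\item[(ii)] If also $v\to1$ as $x_N\to-\infty$, uniformly in $x'$ and $t\le0$, then $v\equiv1$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) By (U2) we can choose $b$ so that $g(x_N-b)\le-1+\delta$ at all points with $t\le0$ and $v<1-\delta$. Lemma~\ref{mp}(ii) gives the inequality for $t\le0$, and the comparison principle extends it to $t>0$.

(ii) Suppose that $v\not\equiv1$. Then there is a smallest $b\in\R$ such that $v\ge g(x_N-b)$ for $t\le0$. By Lemma~\ref{mp}(ii), there are points $(x_n',z_n,t_n)$ with $t_n\le0$ at which $v<g(z_n-b+\frac1n)$ and $v<1-\delta$. The last inequality shows that $(z_n)$ is bounded. Along a subsequence, $z_n\to z$ and $v(\cdot+(x_n',0),\cdot+t_n)\to\tilde v$. We have $\tilde v\ge g(x_N-b)$ for $t\le0$, with equality at $(0,z,0)$. By the strong maximum principle, $\tilde v=g(x_N-b)$ for $t\le0$. This is impossible, since $\tilde v(\cdot,0)\to1$ as $x_N\to-\infty$.
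\end{proof}

\section{Proof of the main result}\label{sec:proof}

Throughout this section, $u\not\equiv1$ is an entire solution of \eqref{eq} satisfying (U2). By Lemma~\ref{slide}(i) we may assume, after a translation, that
\begin{equation}\label{lower}
v\ge g(x_N)\quad\text{in }\R^N\times\R\qquad\text{for all }v\in\cH(u).
\end{equation}
In particular, $x_N$ is bounded above on $Z$. By Lemma~\ref{decay}, there is $\beta>0$ such that
\begin{equation}\label{upperdecay}
E(x,t)\le Ce^{-2\beta x_N^+}\qquad\text{in }\R^N\times\R.
\end{equation}
For $\lambda\in\R$ let $\sigma_\lambda(x):=(x',2\lambda-x_N)$. We consider the reflection inequality
\begin{equation}\label{refl}
u(x,t)\ge u(\sigma_\lambda(x),t)\qquad\text{for }x_N>\lambda,\ t\in\R.
\end{equation}

\begin{lemma}\label{moving}
Inequality \eqref{refl} holds for every $\lambda\in\R$. Consequently $u_N\ge0$.
\end{lemma}

\begin{proof}
For large $\lambda$ we have $u\ge1-\delta$ in $\{x_N>\lambda\}$, and \eqref{refl} follows from Lemma~\ref{mp}(ii). Suppose that \eqref{refl} fails for some $\lambda$, and let $\lambda_*\in\R$ be the supremum of these values. By continuity, \eqref{refl} holds for $\lambda_*$. By Lemma~\ref{mp}(ii), there are $\lambda_n\to\lambda_*$ and points $(x_n',z_n,t_n)$ with $z_n>\lambda_n$ and
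\[
u(x_n',z_n,t_n)<u(x_n',2\lambda_n-z_n,t_n),\qquad u(x_n',z_n,t_n)<1-\delta.
\]
By \eqref{lower}, the sequence $(z_n)$ is bounded. Along a subsequence, $z_n\to z\ge\lambda_*$ and $u(\cdot+(x_n',0),\cdot+t_n)\to v\in\cH(u)$, where $v(0,z,0)\le1-\delta$.

The function $w(x,t):=v(x,t)-v(\sigma_{\lambda_*}(x),t)$ solves an equation of the form \eqref{lin}. It is nonnegative for $x_N>\lambda_*$ and vanishes for $x_N=\lambda_*$. If $z>\lambda_*$, then $w(0,z,0)=0$. If $z=\lambda_*$, the mean value theorem gives $w_N(0,z,0)=2v_N(0,z,0)\le0$. By the strong maximum principle in the first case and Hopf's lemma in the second, $w\equiv0$ for $t\le0$.

So $v$ is even about $\{x_N=\lambda_*\}$ for $t\le0$. By \eqref{lower}, it then tends to $1$ as $x_N\to\pm\infty$, uniformly in $x'$ and $t\le0$. Lemma~\ref{slide}(ii) yields $v\equiv1$, which contradicts $v(0,z,0)\le1-\delta$.
\end{proof}

Next we turn monotonicity into an energy bound.

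\begin{lemma}\label{entropy}
We have $\mu^{y,s}_\tau(\R^N)\le c_W$ for all $y$, $s$ and $\tau$. Consequently
\begin{equation}\label{growth}
\int_{B_r(y)}E(x,t)\,dx\le Cr^{N-1}\qquad\text{for all }y\in\R^N,\ t\in\R,\ r>0.
\end{equation}
\end{lemma}

\begin{proof}
Fix $(y,s)$. By \eqref{gauss} and \eqref{upperdecay},
\begin{equation}\label{moments}
\int e^{\beta x_N}\,d\mu_\tau^{y,s}\le C\quad\text{and}\quad\int x_N^+\,d\mu_\tau^{y,s}\le C\qquad\text{for all }\tau>0.
\end{equation}
Hence \eqref{monoineq} with $\chi(z)=e^{\beta z}$ provides a sequence $\tau_k\to\infty$ such that
\begin{equation}\label{Asmall}
\int e^{\beta x_N}A(x,s-\tau_k)\,G_{\tau_k}(x-y)\,dx\to0.
\end{equation}
By Lemmas~\ref{modica} and \ref{moving}, on every vertical line and at every time,
\begin{equation}\label{line}
\int_\R u_N^2\,dx_N\le\int_\R\sqrt{2W(u)}\,u_N\,dx_N\le c_W.
\end{equation}
Let $L>0$. Since $E=A+u_N^2$, we infer from \eqref{gauss}, \eqref{Asmall} and \eqref{line} that $\limsup_k\mu^{y,s}_{\tau_k}(\{x_N>-L\})\le c_W$. Proposition~\ref{mono} and \eqref{moments} now give, for every $\tau>0$,
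\[
\int(x_N+L)^+\,d\mu_\tau^{y,s}\le\limsup_{k\to\infty}\int(x_N+L)^+\,d\mu_{\tau_k}^{y,s}\le Lc_W+C.
\]
We divide by $L$ and let $L\to\infty$. Finally, \eqref{growth} follows by taking $s=t+r^2$ and $\tau=r^2$.
\end{proof}

\begin{lemma}\label{slab}
There is $b\in\R$ such that $g(x_N)\le u\le g(x_N+b)$ in $\R^N\times\R$.
\end{lemma}

\begin{proof}
\emph{Step 1: little energy lies at large depth.} We claim that for every $\eps>0$ there are $L>0$ and $R_0\ge1$ such that
\begin{equation}\label{tight}
\mu_\tau(\{x_N\le-L\})\le2\eps\qquad\text{for all }\tau\ge R_0^2.
\end{equation}
By Proposition~\ref{mono} and Lemma~\ref{entropy}, $\mu_\tau(\R^N)$ increases to a finite limit $M$. Choose $R_0\ge1$ with $\mu_{R_0^2}(\R^N)>M-\eps$. For large $L$ we have $\int(x_N+L)^+d\mu_{R_0^2}\ge L(M-\eps)$, and by \eqref{moments} also $\int x_N^+\,d\mu_\tau\le\eps L$ for all $\tau$. For $\tau\ge R_0^2$, Proposition~\ref{mono} then gives
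\[
L(M-\eps)\le\int(x_N+L)^+\,d\mu_\tau\le L\,\mu_\tau(\{x_N>-L\})+\eps L.
\]
Since $\mu_\tau(\R^N)\le M$, this proves \eqref{tight}.

\emph{Step 2: the depth of $Z$ is bounded for $t\le0$.} Let $Q_R:=\overline{B_R}\times[-R^2,0]$ and
\[
D(R):=\sup\big(\{0\}\cup\{-x_N:\ (x,t)\in Z\cap Q_R\}\big)\le R.
\]
In this step, $c$ and $C$ do not depend on $\eps$, $L$, $R_0$ or $R$. Since the derivatives of $u$ are bounded, there is $r_0\in(0,1]$ such that $E\ge c$ on $B_{r_0}(y)\times\{s-r_0^2\}$ for every $(y,s)\in Z$.

Let $R\ge R_0$, $(y,s)\in Z\cap Q_R$ and $\tau:=s+2R^2\in[R^2,2R^2]$. The measures $\mu_\tau^{y,s}$ and $\mu_{2R^2}$ both involve $E$ at time $-2R^2$, and $G_\tau(x-y)\le Ce^{|x|/4R}G_{2R^2}(x)$. By Proposition~\ref{mono}, the Cauchy--Schwarz inequality and \eqref{tight},
\begin{equation}\label{depth}
\begin{aligned}
c\,(-y_N-L-1)&\le\int(x_N+L)^-\,d\mu^{y,s}_{r_0^2}\le\int(x_N+L)^-\,d\mu_\tau^{y,s}\\
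&\le C\sqrt\eps\,\Big(\int(x_N^-)^2e^{|x|/2R}\,d\mu_{2R^2}\Big)^{1/2}.
\end{aligned}
\end{equation}
To estimate the last integral, put $S_0:=B_R$ and $S_j:=B_{2^jR}\setminus B_{2^{j-1}R}$ for $j\ge1$. Suppose that $x\in S_j$ and $d:=x_N^->2D(2^{j+2}R)$. Then the cylinder $\overline{B_{d/2}(x)}\times[-2R^2-d^2/4,-2R^2]$ lies in $Q_{2^{j+2}R}\cap\{x_N\le-d/2\}$, so it does not meet $Z$. Hence $E(x,-2R^2)\le Ce^{-cd}$ by Lemma~\ref{decay}. Using \eqref{growth} on the rest of $S_j$, we get
\[
\int_{S_j}(x_N^-)^2E(x,-2R^2)\,dx\le C\,(2^jR)^{N-1}\big(1+D(2^{j+2}R)\big)^2.
\]
On $S_j$ we have $e^{|x|/2R}G_{2R^2}(x)\le C\,16^{-j}(2^jR)^{1-N}$. So \eqref{depth} yields
\begin{equation}\label{iterate}
1+D(R)\le L+2+C\sqrt\eps\,\Big(\sum_{j\ge0}16^{-j}\big(1+D(2^{j+2}R)\big)^2\Big)^{1/2}\qquad\text{for }R\ge R_0.
\end{equation}
For $\eta>0$ let
\[
K_\eta:=\sup_{R\ge R_0}\frac{1+D(R)}{1+\eta R},
\]
which is finite because $D(R)\le R$. We have $1+D(2^{j+2}R)\le2^{j+2}K_\eta(1+\eta R)$. Thus \eqref{iterate} gives $K_\eta\le L+2+C_1\sqrt\eps\,K_\eta$, with $C_1$ independent of $\eps$ and $\eta$. We fix $\eps$ with $C_1\sqrt\eps\le\frac12$ and obtain $K_\eta\le2(L+2)$. Letting $\eta\to0$, we conclude that $D$ is bounded.

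\emph{Step 3: conclusion.} By Step 2, there is $L_1$ such that $|u|>1-\delta$ on the connected set $\{x_N<-L_1,\ t\le0\}$. By Lemma~\ref{decay}, $u$ tends to $1$ or to $-1$ as $x_N\to-\infty$, uniformly in $x'$ and $t\le0$. The limit $1$ is excluded, since $u_N\ge0$ and $u\not\equiv1$. The upper bound now follows from Lemma~\ref{slide}(i), applied to $-u(x',-x_N,t)$ and the potential $s\mapsto W(-s)$.
\end{proof}

We can now rotate the hyperplanes. Let $S$ be the unit sphere of space-time $\R^N\times\R$, let $S_+:=\{\nu\in S:\ \nu_N>0\}$, where $\nu_N$ is the $x_N$-component of $\nu$, and put
\[
\cM:=\{\nu\in S:\ \partial_\nu u\ge0\text{ in }\R^N\times\R\}.
\]
Thus $\nu\in\cM$ means that $u$ satisfies the reflection inequality at every hyperplane with normal $\nu$.

\begin{lemma}\label{rotate}
Every $\nu\in\cM\cap S_+$ has a neighborhood in $S$ which is contained in $\cM$.
\end{lemma}

\begin{proof}
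We first show that $\inf_Z\partial_\nu u>0$. By Lemma~\ref{slab}, $x_N$ is bounded on $Z$. So if the infimum is zero, there is $v\in\cH(u)$ such that $\partial_\nu v\ge0$, with equality at some point with $t=0$. Then $\partial_\nu v\equiv0$, by the strong maximum principle for $t\le0$ and by uniqueness for $t>0$. Hence $v$ is constant on lines with direction $\nu$. Since $\nu_N>0$, this contradicts $g(x_N)\le v\le g(x_N+b)$.

As $\nabla u$ and $u_t$ are bounded, we have $\partial_{\nu'}u>0$ on $Z$ for all $\nu'\in S$ close to $\nu$. Outside $Z$ we have $W''(u)\ge m^2$. Lemma~\ref{mp}(i) therefore gives $\nu'\in\cM$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{general}]
The set $\cM$ is closed, and it meets $S_+$ by Lemma~\ref{moving}. Since $S_+$ is connected, Lemma~\ref{rotate} shows that $\overline{S_+}\subset\cM$. In particular, $\pm\nu\in\cM$ whenever $\nu_N=0$. So $u$ is independent of $x'$ and $t$. It is then a nondecreasing solution of $u''=W'(u)$ with limits $\pm1$, that is, a translate of $g$.
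\end{proof}

\section{Zero sets of logarithmic height}\label{sec:log}

In this section $W(u)=\frac14(1-u^2)^2$, and $u$ is a solution of \eqref{ACs}. We use the following two results.
\begin{itemize}
\item[(HT)] (Hutchinson and Tonegawa \cite{HT}.) Suppose that $R^{1-N}\int_{B_R}E$ is bounded for $R\ge1$. Then every sequence $R_n\to\infty$ has a subsequence along which the measures $R_nE(R_nx)\,dx$ converge to $c_W\|\mathbf V\|$, where $\mathbf V$ is a stationary integral $(N-1)$-varifold in $\R^N$.
\item[(Wa)] (Wang \cite{W}.) If $\Theta(u)=1$, then $u$ is a planar layer.
\end{itemize}

Monotonicity in $x_N$ is no longer available. In place of \eqref{line}, we show that interfaces are far apart on vertical lines on which $A$ is small.

\begin{lemma}\label{gap}
Let $\eps\in(0,1)$, $R\ge3$ and $d:=\frac{1-\eps}{\sqrt2}\log R$. Suppose that $x'\in\R^{N-1}$ and $p\in\R$ satisfy
\[
\int_{p-1}^{p+2d+1}A(x',z)\,dz\le R^{\eps-2}.
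\]
Then $\int_p^{p+2d}E(x',z)\,dz\le c_W+CR^{-\eps}\log R$, where $C$ depends only on $N$.
\end{lemma}

\begin{proof}
Let $U:=u(x',\cdot)$ and $I:=[p,p+2d]$. By Lemma~\ref{modica},
\begin{equation}\label{harnack}
|\nabla u|\le\frac{1-u^2}{\sqrt2}\le\sqrt2\,(1-|u|).
\end{equation}
Let $z_0\in I$ be a critical point of $U$, and put $a:=1-|U(z_0)|$. Suppose that $U(z_0)\ge0$; the other case is symmetric. By \eqref{harnack}, we have $1-u\le Ca$ and $W(u)\ge ca^2$ on $B_2((x',z_0))$. Schauder estimates for the equation $\Delta(1-u)=u(1+u)(1-u)$ give $|U'(z)|\le Ca|z-z_0|$ for $|z-z_0|\le1$. Hence
\[
A(x',z)\ge W(U(z))-\tfrac12U'(z)^2\ge ca^2
\]
on an interval of fixed length around $z_0$, and so $a^2\le CR^{\eps-2}$. Using \eqref{harnack} again, we find
\[
1-|U(z)|\le ae^{\sqrt2d}\le CR^{-\eps/2}\quad\text{and}\quad E(x',z)\le CR^{-\eps}\qquad\text{for }|z-z_0|\le d.
\]

Now remove from $I$ the intervals $[z_0-d,z_0+d]$ for all critical points $z_0\in I$. The removed set carries energy at most $CR^{-\eps}\log R$. Since $I$ has length $2d$, each removed interval contains an endpoint of $I$. So what remains is a single, possibly empty, interval $I'$, and $U$ is monotone on it. As in \eqref{line}, $\int_{I'}(U')^2\le c_W$. The claim follows from $E=A+(U')^2$.
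\end{proof}

\begin{proof}[Proof of Theorem~\ref{logthm}]
Let $H(x'):=\kappa\log(1+|x'|)+C_0$. We may assume that $u>0$ in $\{x_N>H(x')\}$. By \eqref{ball} and the argument which showed that (U1) implies (U2), we have $u>1-\delta$ at the center of every sufficiently large ball in which $u$ is positive. Since $H$ is Lipschitz, Lemma~\ref{decay} gives
\begin{equation}\label{logdecay}
E(x)\le Ce^{-c_1(x_N-H(x'))^+}\qquad\text{for some }c_1>0.
\end{equation}
By Proposition~\ref{mono}, the limit $\Theta:=c_W^{-1}\lim_{\tau\to\infty}\mu_\tau(\R^N)\in(0,\infty]$ exists.

\emph{Step 1.} We claim that
\begin{equation}\label{key}
\Theta\,(\sqrt2\,k-\kappa)\le\frac{k(k+1)}{\sqrt2}\qquad\text{for every integer }k>\kappa/\sqrt2.
\end{equation}
Fix $\eps\in(0,1)$, put $K:=\kappa+2k+2$, and choose $\beta\in(0,c_1)$ with $\beta(\kappa+K)\le\eps/2$. By \eqref{gauss} and \eqref{logdecay},
\[
\int e^{\beta x_N}\,d\mu_\tau\le C\int e^{\beta H(x')}\rho_\tau(x')\,dx'\le C\tau^{\beta\kappa/2}\qquad\text{for }\tau\ge1.
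\]
Integrating \eqref{monoineq} with $\chi(z)=e^{\beta z}$ over dyadic intervals of $\tau$, we find a sequence of radii $R\to\infty$ such that
\[
\int e^{\beta x_N}A\,G_{R^2}\,dx\le CR^{\beta\kappa-2}.
\]
All limits below are taken along this sequence. With $\ell:=\log R$, it follows that
\[
\int_{\R^{N-1}}\rho_{R^2}(x')\int_{-K\ell}^{K\ell}A(x',z)\,dz\,dx'\le CR^{\eps/2-2}.
\]
Call $x'$ \emph{good} if $|x'|\le R\ell$ and the inner integral is at most $R^{\eps-2}$. By Chebyshev's inequality and the Gaussian tail bound, the remaining points have $\rho_{R^2}$-measure at most $CR^{-\eps/2}$.

Let $d$ be as in Lemma~\ref{gap}, and set
\[
h:=(\kappa+\eps)\ell,\qquad L:=2kd-h,\qquad F(x'):=\int_\R(z+L)^+E(x',z)\,dz.
\]
Let $x'$ be good and $R$ large. Then $H(x')\le h-\eps\ell/2$, so by \eqref{logdecay} the range $z>h$ contributes $o(1)$ to $F(x')$. The range $[-L,h]$ consists of the $k$ intervals $[-L+2(j-1)d,\,-L+2jd]$, $j=1,\dots,k$. Lemma~\ref{gap} applies to each of them, and $z+L\le2jd$ on the $j$-th one. Hence
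\[
F(x')\le c_W\,d\,k(k+1)+o(1),\qquad\text{uniformly for good }x'.
\]
For arbitrary $x'$, \eqref{logdecay} gives $F(x')\le C(\ell+\log(1+|x'|))^2$. By the Cauchy--Schwarz inequality, the points which are not good therefore contribute at most $C\ell^2R^{-\eps/4}=o(1)$ to $\int F\rho_{R^2}\,dx'$. For fixed $\tau$, Proposition~\ref{mono} and \eqref{gauss} now give
\[
L\,\mu_\tau(\R^N)+\int x_N\,d\mu_\tau\le\int(x_N+L)^+\,d\mu_\tau\le\int(x_N+L)^+\,d\mu_{R^2}\le c_W\,d\,k(k+1)+o(1).
\]
We divide by $\ell$ and let $R\to\infty$, then $\eps\to0$, and finally $\tau\to\infty$. This proves \eqref{key}. In particular, $\Theta<\infty$.

\emph{Step 2.} We show that $\Theta$ is an integer and equals $\Theta(u)$. Since $\Theta<\infty$, the quantity $R^{1-N}\int_{B_R}E$ is bounded. Let $\mathbf V$ be any limit as in (HT). The growth bound allows us to pass to the limit in Gaussian integrals, so $\int G_\tau\,d\|\mathbf V\|=\Theta$ for every $\tau>0$. By the monotonicity formula for stationary varifolds \cite{Si}, $\mathbf V$ is a cone, and $x$ is tangent to $\mathbf V$ at $\|\mathbf V\|$-almost every $x$. Testing stationarity with the vector field $(0,\dots,0,G_1)$ therefore gives
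\[
\int x_N\,G_1\,d\|\mathbf V\|=0.
\]
By \eqref{logdecay}, $\|\mathbf V\|$ is supported in $\{x_N\le0\}$, and hence in $\{x_N=0\}$. By the constancy theorem \cite{Si}, $\mathbf V$ is this hyperplane with a constant integer multiplicity, which must be $\Theta$. As this holds for every limit $\mathbf V$, the density $\Theta(u)$ exists and equals $\Theta$.

\emph{Step 3.} If $\Theta\le\kappa/\sqrt2$, then clearly $\Theta\le1+\sqrt2\,\kappa$. Otherwise we take $k=\Theta$ in \eqref{key} and obtain $2\Theta-\sqrt2\,\kappa\le\Theta+1$, which is the same bound. If $\kappa<1/\sqrt2$, it follows that $\Theta(u)=1$, and $u$ is a planar layer by (Wa).
\end{proof}

\end{document}
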